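\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem*{theorem}{Theorem}
\newtheorem{atheorem}{Theorem}
\renewcommand{\theatheorem}{\Alph{atheorem}}
\theoremstyle{definition}
\newtheorem{df}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Kh}{\mathit{Kh}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Aff}{\mathrm{Aff}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\lra}{\longrightarrow}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Khovanov homology and exotic diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

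\begin{document}

\begin{abstract}
We use the Khovanov complex to define an invariant of loops of surfaces in the $4$-ball, and we compute it on cycles indexed by the edges of a state graph. As a consequence we obtain, without gauge theory or Floer homology, diffeomorphisms of compact orientable $4$-manifolds which are topologically isotopic to the identity and have infinite order up to smooth isotopy.
\end{abstract}
\maketitle

\section{Introduction}

Khovanov homology \cite{Kh} assigns to an oriented link $L$ a family of abelian groups $\Kh^{i,j}(L)$, computed from the resolutions of a diagram. It is functorial: a smooth oriented surface $\Sigma\subset B^4$ with boundary $L$ induces a homomorphism
\[\Kh(\Sigma)\colon \Kh^{0,-\chi(\Sigma)}(L)\lra \bZ,\]
which up to sign depends only on the isotopy class of $\Sigma$ relative to $L$ \cite{Jac,BN,Kh2}.

These maps are combinatorial, and yet they see the difference between the smooth and the topological categories. Hayden and Sundberg \cite{HS} used them to tell apart surfaces that are topologically isotopic. Later, Ren and Willis reached compact $4$-manifolds by means of the skein lasagna modules of \cite{MWW}, and Nahm found a direct argument that also applies to contractible manifolds:

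\begin{theorem}[\cite{RW,Nahm}]
Khovanov homology distinguishes certain pairs of homeomorphic compact orientable smooth $4$-manifolds.
\end{theorem}

There is a third basic exotic phenomenon in dimension four. A diffeomorphism of a compact $4$-manifold that fixes the boundary is \emph{exotic} if, relative to the boundary, it is isotopic to the identity through homeomorphisms but not through diffeomorphisms. The first examples are due to Ruderman \cite{Rub}, and many others are known by now \cite{BK,KM,KMT}. To our knowledge, all of them are detected by invariants that count solutions of differential equations. (Watanabe's configuration space integrals \cite{Wat} avoid this, but the exotic classes they detect lie in higher homotopy groups of diffeomorphism groups.) This leaves the question
\begin{quote}
\emph{Can Khovanov homology detect an exotic diffeomorphism of a compact orientable $4$-manifold?}
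\end{quote}
The maps $\Kh(\Sigma)$ are not enough, because they are unchanged by every diffeomorphism of $B^4$ that fixes the boundary (see \cite[Section 2]{Nahm}). In this paper we answer the question affirmatively by moving one step away from them, from homological degree $0$ to homological degree $1$. To each cycle $\beta$ of degree $1$ in the Khovanov complex of $L$ we associate a homomorphism
\[\kappa_\beta\colon \pi_1\{\text{surfaces in $B^4$ with boundary $L$}\}\lra \Aff(\bZ)=\{n\mapsto \pm n+k\},\]
well defined up to conjugation.

The cycles on which we compute it are analogous to the states with one merging in the model of the almost-extreme Khovanov complex given by Cantero Mor\'an and Silvero \cite{CS}, which extends \cite{PSa,PSi}. They sort the states by the number of mergings that separate them from an extreme state, and they trade the circles of a state for the edges and components of a graph. Our cycles are also carried by edges, and our first result shows that $\kappa$ pairs them with the loops of a surface modelled on the graph.

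More precisely, let $\Sigma$ be a surface with boundary diagram $D$, and let $\alpha$ be a state cycle of $D$ (Definition \ref{df:statecycle}). Let $G$ be a connected simple bipartite plane graph and let $A_G$ be the Seifert surface with a disc for each vertex and a positive band for each edge. Each edge $e$ gives a cycle $\beta_e$ for the boundary of $\Sigma\natural A_G$, obtained from $\alpha$ by one merging along $e$.

\begin{atheorem}\label{thm:a}
Attach a tube to $\Sigma\natural A_G$, and let $\ell$ be a loop of surfaces obtained by sliding one foot of the tube around a simple cycle $\gamma$ of $G$. Then $\kappa_{\beta_e}(\ell)$ is the translation by $\pm\Kh(\Sigma)(\alpha)$ if $e$ belongs to $\gamma$, and it is the identity otherwise.
\end{atheorem}

A surface may be the result of attaching a tube in two different ways. We construct one with two compressing discs that are topologically isotopic, and such that the number $\Kh(\Sigma)(\alpha)$ is $\pm1$ for the first compression and $0$ for the second. Comparing the two slides gives our main result:

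\begin{atheorem}\label{thm:b}
For every $r\geq1$ there is a Seifert surface, pushed into $B^4$, whose exterior $X$ admits diffeomorphisms $f_1,\ldots,f_r$ fixing $\partial X$ and such that:
\begin{itemize}
\item[(i)] Each $f_j$ is topologically isotopic to the identity relative to $\partial X$.
\item[(ii)] The subgroup of $\pi_0\Diff(X,\partial X)$ that they generate has abelianization $\bZ^r$.
\end{itemize}
In particular, all non-zero powers of each $f_j$ are exotic.
\end{atheorem}

The topological part relies on Freedman's theory, through a theorem of Conway and Powell \cite{CP}. The smooth part uses only the Khovanov complex and general position.

Several ingredients have precedents. Comparing two copies of one model diffeomorphism is Ruderman's strategy \cite{Rub}, and our model, obtained by dragging an arc, is a relative of the barbell maps of Budney and Gabai \cite{BG}. The construction of $\kappa$ extends to one more parameter the local uniqueness argument of \cite{BN,Kh2}; a homotopy coherent theory for braids was developed in \cite{LMRSW}. The homotopy that slides a dot across a crossing appears in \cite{HN,BS}. Our starting discs were distinguished in \cite{SS,HS}, and the idea of following them through Whitehead doubling comes from \cite{GHKP}.

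Our manifolds have non-empty boundary and infinite cyclic fundamental group, and the following remains open:
\begin{quote}
\emph{Can Khovanov homology detect an exotic diffeomorphism of a simply connected, or of a closed, $4$-manifold?}
\end{quote}

The paper is organized as follows. In Section 2 we write the cobordism maps as state sums. In Section 3 we define $\kappa$ and give two rules for computing it. In Section 4 we introduce the cycles $\beta_e$ and prove Theorem \ref{thm:a}. In Section 5 we construct the pair of discs, and in Section 6 we prove Theorem \ref{thm:b}.

\section{State sums of surfaces}

\subsection{The Khovanov complex}
Let $V=\bZ[x]/(x^2)$ be Khovanov's Frobenius algebra, where $1$ and $x$ have quantum degrees $1$ and $-1$. Its counit and comultiplication are
\[\epsilon(1)=0,\quad \epsilon(x)=1,\qquad \Delta(1)=1\otimes x+x\otimes 1,\quad \Delta(x)=x\otimes x.\]
The associated TQFT extends to surfaces with dots, a dot acting as multiplication by $x$. It satisfies the \emph{neck cutting relation}: a surface containing a cylinder induces the sum of the two maps obtained by replacing the cylinder with two discs and dotting one of them.

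Let $D$ be an oriented link diagram in an oriented $2$-sphere. For each crossing $c$, let $\Lambda_c$ be the complex $\bZ\xrightarrow{1}\bZ$ whose generators are the $0$- and the $1$-smoothing of $c$, graded so that the oriented smoothing has degree $0$. The oriented smoothing is the $0$-smoothing if and only if $c$ is positive. A state $u$ determines a generator $e_u$ of $\bigotimes_c\Lambda_c$ and a set of circles $Z(u)$, and the Khovanov complex is
\[C(D)=\bigoplus_u V^{\otimes Z(u)}\otimes e_u.\]
Its differential is the sum over all $c$ of the saddle at $c$ tensored with the differential of $\Lambda_c$, with the Koszul sign rule. We write $h_c$ for the map of degree $-1$ given in the same way by the reverse saddle and the inverse of the differential of $\Lambda_c$. It vanishes on the states in which $c$ is $0$-smoothed. A single superscript on a complex denotes the homological degree.

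We read a surface $\Sigma$ in the $4$-ball as a cobordism from its boundary to the empty link. If $\Sigma$ has a dot on a component with non-empty boundary, then the dot can be moved to the boundary of that component, and this changes $\Kh(\Sigma)$ at most by a sign.

Given an orientation $o$ of $D$, write $w(D,o)$ for the writhe, $s(D,o)$ for the number of Seifert circles, and $\psi(D,o)$ for the oriented state with all circles labelled by $x$. It is a cycle \cite{Pla}. The following fact is well known.

\begin{lemma}\label{lem:psi}
If $D$ bounds a union $\Sigma$ of $m$ disjoint discs and $o$ is any orientation with $w(D,o)-s(D,o)=-m$, then $\Kh(\Sigma)(\psi(D,o))=\pm1$.
\end{lemma}

\begin{proof}
Reorienting some discs changes $\Kh(\Sigma)$ at most by a sign, so we may orient $\Sigma$ by $o$. Deform $V$ to $\bZ[x]/(x^2-x)$. The canonical cycle of $o$ labels the Seifert circles by $x$ and $x-1$. A cobordism without closed components sends its class to a sum, with coefficients $\pm1$, of the canonical classes of the compatible orientations (see \cite[Proposition 4.1]{Ras}, and \cite{Sano} for integer coefficients). Hence $\Sigma$ sends it to $\pm1$. This cycle is $\psi(D,o)$ plus terms of quantum degree greater than $-m$. The deformed map raises the quantum degree by at least $m$, so it kills those terms, and its part of degree exactly $m$ is $\Kh(\Sigma)$.
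\end{proof}

\subsection{State sums}
We identify the $4$-ball with $B^3\times[-1,1]$, write $\pi$ for the projection to $B^3$, and call the last coordinate the \emph{height}. A \emph{surface} will be a compact oriented smooth surface $\Sigma\subset B^3\times(-1,1)$ without closed components, properly embedded, which near its boundary is the radial product of a link with generic projection. It may carry one dot in its interior.

Let $N$ be obtained from a round ball $B\subset B^3$ by removing the interiors of disjoint round balls $B_1,\ldots,B_k$ contained in the interior of $B$. We say that $\Sigma$ is \emph{regular over $N$} if the following hold:
\begin{itemize}
\item over $N$, the map $\pi|_\Sigma$ is an immersion whose only multiple points are transverse double points;
\item its sheets and double curves are transverse to $\partial N$;
\item if the dot projects to $N$, it projects to a simple point in the interior of $N$.
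\end{itemize}
In this case $\Sigma$ determines link diagrams $D_B,D_{B_1},\ldots,D_{B_k}$ in the boundary spheres, each of which we view from outside.

The two sheets along a double curve are oriented and ordered by height, so near the curve $\pi(\Sigma)$ is the product of a crossing and the curve. Hence each double curve has two smoothings, one of which is oriented. A choice $\rho$ of smoothings for all double curves gives a surface $\Sigma_\rho$ embedded in $N$. It is a cobordism from a state of $D_B$ to states of the $D_{B_i}$. We define the \emph{state sum}
\[T_N=\sum_\rho\pm\Sigma_\rho\colon C(D_B)\lra C(D_{B_1})\otimes\cdots\otimes C(D_{B_k})\]
by applying the TQFT, with the following signs.

A double arc with one end in $\partial B$ and the other in some $\partial B_i$ joins crossings $c,c'$ of the same sign, and we assign to it the identity $\Lambda_c\to\Lambda_{c'}$. Any other double arc joins crossings of opposite signs, so that $\Lambda_c$ and $\Lambda_{c'}$ are dual complexes. We assign to it the evaluation $\Lambda_c\otimes\Lambda_{c'}\to\bZ$ if its ends lie in $\partial B$, and the coevaluation otherwise. Each of these chain maps is defined up to sign, and has one term for each smoothing of the arc. To the smoothings of a closed double curve we assign $1$ and $-1$, the two terms of the supertrace of the identity of $\Lambda_c$. The tensor product over all double curves gives the sign of each $\rho$.

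There are thus two opposite \emph{sign conventions} for $T_N$. The map $T_N$ preserves the homological degree. It is a chain map, because a saddle can be slid along a double arc from one end to the other. Concatenating double arcs composes the corresponding identities, evaluations and coevaluations. Therefore, if $N'$ is a disjoint union of holed balls glued into the holes of $N$, then
\begin{equation}\label{eq:glue}
T_{N\cup N'}=T_{N'}\circ T_N,
\end{equation}
and sign conventions for two of these state sums determine the one for the third.

\subsection{Trivial balls}
\begin{df}
A round ball $B$ in the interior of $B^3$ is \emph{trivial} for $\Sigma$ if the regularity conditions hold along $\partial B$, the diagram $D_B$ represents an unlink, and the part $\Sigma_B$ of $\Sigma$ over $B$ is a union of discs.
\end{df}

If the unlink has $m$ components, then the homology of $C(D_B)$ is $V^{\otimes m}$, concentrated in homological degree $0$. Write $t_B=\Kh(\Sigma_B)\colon H^0(C(D_B))\to\bZ$. If $\Sigma_B$ has no dot then, by Lemma \ref{lem:psi} for a crossingless diagram and by degree reasons, $t_B=\pm\epsilon^{\otimes m}$. If it has a dot, this map is precomposed with multiplication by $x$ on the corresponding factor. In both cases $t_B$ is surjective.

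Recall that the projection of a generic surface is regular away from finitely many triple points and cross-caps \cite{CaS}. Small balls around these points are trivial.

\begin{lemma}\label{lem:compare}
Suppose that $\Sigma$ is generic over a ball $B$, and let $B_1,\ldots,B_k$ be sufficiently small balls around its triple points and cross-caps. Then, in homology,
\[(t_{B_1}\otimes\cdots\otimes t_{B_k})\circ T_N=\pm\Kh(\Sigma_B).\]
\end{lemma}

\begin{proof}
Remove a point of $\partial B\smallsetminus D_B$, identify the rest of $B$ with a half-space, and slice it generically by planes. This gives a movie of $\Sigma_B$, and the state sum is the composition of the state sums of the slabs containing one event each. For births, deaths, saddles and dots we get the usual maps. An extremum of a double curve is a second Reidemeister move. Its two smoothings are a product and the union of a saddle and a disc, which are the two terms of the usual map \cite[Section 4.3]{BN}.

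A cross-cap or a triple point is a first or third Reidemeister move between tangles $Q$ and $Q'$, and $D_{B_i}$ is the union of $Q$ and the reflection of $Q'$. The complex of morphisms from $Q$ to $Q'$ in the dotted cobordism category is dual to $C(D_{B_i})$. The state sum of the slab, followed by a chain map representing $t_{B_i}$, is induced by the morphism that corresponds to this chain map. The homotopy classes of morphisms of bidegree $(0,0)$ form the dual of $\Kh^{0,-m}(D_{B_i})\cong\bZ$. Both $t_{B_i}$ and the Reidemeister equivalence generate this group, so they agree up to sign.
\end{proof}

\section{Loops of surfaces}

Fix a link in $\partial B^3\times(-1,1)$ with diagram $D$, and a cycle $\beta\in C^1(D)$. Let $\cS(D)$ be the space of unparametrized surfaces with this boundary, with or without a dot. The members of a compact family are assumed to agree in a fixed collar.

\subsection{Tame surfaces}
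A surface $\Sigma$ is \emph{tame} if all multigerms of $\pi|_\Sigma$ are finitely $\mathcal{A}$-determined. We use two standard facts from singularity theory. See \cite{Wall} for finite determinacy, and \cite{Gor,HK} for the degenerations that occur in these dimensions.
\begin{enumerate}
\item[(S1)] In a generic family of maps from a compact surface to $\bR^3$ with at most two parameters, all multigerms of all members are finitely determined.
\item[(S2)] A finitely determined multigerm from a surface to $\bR^3$ is, away from its base point, an immersion whose only multiple points are transverse double points. The components of each of its branches generate an ideal of finite codimension.
\end{enumerate}
Since being an embedding is an open condition, (S1) implies that loops in $\cS(D)$, and homotopies between them, can be approximated by families of tame surfaces. A point of $\pi(\Sigma)$ is \emph{singular} if it is neither an immersed simple point nor a transverse double point, or if it is a double point lying under the dot. By (S2), a tame surface has finitely many singular points, and each has finitely many preimages.

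\begin{lemma}\label{lem:small}
Each singular point of a tame surface is the centre of arbitrarily small trivial balls.
\end{lemma}

\begin{proof}
The regularity conditions along the boundary hold for almost every small radius $\delta$, by Sard's theorem. The preimages of the point have different heights, so over a small ball the branches through them occupy disjoint ranges of heights. It is then enough to see that each branch is a disc with unknotted boundary. This is clear if the branch is immersed by $\pi$.

Otherwise its tangent plane contains the vertical direction. In suitable orthonormal coordinates the branch is $(y,z)\mapsto(y,f(y,z),g(y,z),z)$, where $z$ is the height and $f,g$ vanish to second order at the origin. Near the origin, the function $d=y^2+f^2+g^2$ satisfies $d_{yy}>0$, so $\mu(z)=\min_y d(y,z)$ is smooth. By (S2), some power $z^k$ lies in the ideal $(y,f,g)$, whence $\mu(z)\geq Cz^{2k}$ with $C>0$. Thus $\mu$ vanishes to finite order at $0$, and $\mu'(z)\neq0$ for small $z\neq0$. It follows that $\{d\leq\delta^2\}$ is a disc, and that the height has exactly two critical points on its boundary, where $\mu(z)=\delta^2$. A knot with a single maximum is trivial.
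\end{proof}

\begin{df}
A \emph{cover} of $\Sigma$ is a finite set $\cB$ of disjoint trivial balls such that $\Sigma$ is regular over the complement $N$ of their interiors in $B^3$. We write
\[C_\cB=\bigotimes_{B\in\cB}C(D_B),\qquad t_\cB=\bigotimes_{B\in\cB}t_B,\qquad T_\cB=T_N\colon C(D)\lra C_\cB.\]
A cover $\cB'$ \emph{refines} $\cB$ if each of its balls either belongs to $\cB$ or lies in the interior of a ball of $\cB$.
\end{df}

The homology of $C_\cB$ is free and concentrated in degree $0$, and $t_\cB\colon H^0(C_\cB)\to\bZ$ is surjective. By Lemma \ref{lem:small}, a tame surface has covers, and any two of them have a common refinement. If $\cB'$ refines $\cB$, the state sums of the regions between them give a chain map $R\colon C_\cB\to C_{\cB'}$, and $R\circ T_\cB=T_{\cB'}$ by \eqref{eq:glue}.

\begin{lemma}\label{lem:refine}
In homology, $t_{\cB'}\circ R=\pm t_\cB$.
\end{lemma}

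\begin{proof}
Perturb the surface and its dot inside the balls of $\cB'$ to make them generic. This does not change $R$, $t_\cB$ or $t_{\cB'}$. Let $\cB''$ consist of small balls around the triple points and cross-caps, with refinement map $R'\colon C_{\cB'}\to C_{\cB''}$. Lemma \ref{lem:compare} gives $t_{\cB'}=\pm t_{\cB''}R'$ and $t_\cB=\pm t_{\cB''}R'R$.
\end{proof}

\subsection{The homomorphism $\kappa_\beta$}
An \emph{affine line} is a set with a free and transitive action of an infinite cyclic group. We do not choose a generator, so its automorphism group is isomorphic to $\Aff(\bZ)$. Given a cover $\cB$ of $\Sigma$, define
\[\cL_\cB=\{\zeta\in C^0_\cB\mid d\zeta=T_\cB(\beta)\}\,\big/\,\{\text{cycles $\xi\in C^0_\cB$ with $t_\cB[\xi]=0$}\}.\]
This set is not empty, because $H^1(C_\cB)=0$, and it is an affine line under the group $H^0(C_\cB)/\ker t_\cB$. We identify the lines given by the two sign conventions for $T_\cB$ through $\zeta\mapsto-\zeta$.

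By Lemma \ref{lem:refine}, a refinement induces an isomorphism of affine lines $R\colon\cL_\cB\to\cL_{\cB'}$, where the sign of $R$ is fixed by \eqref{eq:glue}. These isomorphisms are compatible with composition. Since any two covers have a common refinement, all the lines $\cL_\cB$ of a tame surface are canonically identified with a single line $\cL(\Sigma)$.

\begin{proposition}\label{prop:kappa}
The lines $\cL(\Sigma)$ form a local system on the space of tame surfaces. Its monodromy along a loop depends only on the homotopy class of the loop in $\cS(D)$, and defines a homomorphism
\[\kappa_\beta\colon\pi_1(\cS(D),\Sigma)\lra\operatorname{Aut}\cL(\Sigma)\cong\Aff(\bZ).\]
\end{proposition}

\begin{proof}
A cover $\cB$ of $\Sigma$ is a cover of every surface close to $\Sigma$. Indeed, regularity is an open condition, and over $N$ the projection of a nearby surface is carried to that of $\Sigma$ by a diffeomorphism close to the identity. This matches crossings, double curves and smoothings, so $C_\cB$, $T_\cB$ and $\pm t_\cB$ are locally constant. The same holds for refinement maps. Hence each cover trivializes $\cL$ near $\Sigma$, and the transition between two trivializations, computed through a common refinement, is locally constant.

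The monodromy along a tame loop is a composition of finitely many such transitions, so it takes the same value on all sufficiently close tame loops. By (S1), any homotopy between tame loops can be approximated by a homotopy through tame surfaces, and along the latter the monodromy is constant. Finally, again by (S1), every class in the fundamental group has a tame representative.
\end{proof}

Freely homotopic loops have conjugate monodromies. In particular, it makes sense to say that the monodromy of a free loop is the translation by $\pm k$.

\subsection{Sliding a tube}
Let $F$ be an oriented surface without dots in a $4$-manifold $W$, and let $\lambda$ be an arc meeting $F$ only at its endpoints $p$ and $q$, where it is normal to $F$. Let $S$ be the oriented surface obtained by attaching to $F$ a thin tube along $\lambda$.

\begin{df}\label{df:slide}
A \emph{slide} is an isotopy $G_t$ of $W$, supported in the interior and starting at the identity, such that:
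\begin{enumerate}
\item $G_t(F)=F$ for all $t$;
\item all $G_t$ are the identity near a fixed subarc of $\lambda$ ending at $q$;
\item $G_1$ is the identity near $\lambda$.
\end{enumerate}
If the tube is thin enough, then $G_t(S)$ is a loop of surfaces. We say that it is obtained by \emph{sliding the foot $p$} around the loop $G_t(p)$ of $F$.
\end{df}

\begin{lemma}\label{lem:tube}
For a slide in the $4$-ball, the loop $G_t(S)$ and the loop of dotted surfaces $(F,G_t(p))$ have conjugate monodromies.
\end{lemma}

\begin{proof}
The projections of $F$ and of the moving part of the arcs $G_t(\lambda)$ form a compact set of measure zero in $B^3$. After conjugating by a small diffeomorphism, we may thus assume that the fixed subarc contains a horizontal segment whose projection meets neither $\pi(F)$ nor the projection of any other point of any $G_t(\lambda)$. Take the tube very thin, and horizontal and round along this segment. Then there is a small region $U\subset B^3$, shaped as a solid cylinder, over which every $G_t(S)$ is one and the same embedded cylinder. Make the loop tame by a perturbation away from $U$, and use only covers disjoint from $U$.

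Replace the cylinder with two discs. Let $S^p_t$ and $S^q_t$ be the loops obtained by dotting the disc on the side of $p$ and the disc on the side of $q$, respectively. The three loops have the same $C_\cB$, $t_\cB$ and refinement maps, and neck cutting in each $\Sigma_\rho$ gives
\[T_\cB=T^p_\cB+T^q_\cB.\]
Hence $(\zeta^p,\zeta^q)\mapsto\zeta^p+\zeta^q$ is a map $\cL(S^p_t)\times\cL(S^q_t)\to\cL(G_t(S))$ of local systems over the circle, and it is an isomorphism in each variable.

The cut surface is $F$ with two fingers along $\lambda$. Retracting them, and applying $G_t$ to the retraction, shows that $S^p_t$ is freely homotopic to $(F,G_t(p))$ and that $S^q_t$ is freely homotopic to the constant loop $(F,q)$. So $\cL(S^q_t)$ has a section, and adding it identifies the other two local systems.
\end{proof}

\subsection{Sliding a dot}
\begin{lemma}\label{lem:dot}
Let $F$ be a generic surface without dots, with a cover $\cB$. Let $\gamma$ be a loop in $F$ whose projection avoids the balls of $\cB$. Suppose that $\gamma$ crosses the preimage of the double curves transversely an even number $k$ of times, and that each time it crosses a double arc of the complement of the balls that ends at a positive crossing $c_i$ of $D$. Then the monodromy of the loop $(F,\gamma(t))$ has the form
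\[\zeta\longmapsto\zeta+T_\cB\Bigl(\sum_{i=1}^k\pm h_{c_i}(\beta)\Bigr),\]
where $T_\cB$ is the state sum of $F$ without the dot.
\end{lemma}

\begin{proof}
The dotted state sum is constant while the dot crosses no double curve. Consider one crossing, of the arc that ends at $c$. Add to the cover a small ball $B$ around the point where it takes place, and let $T'$ be the state sum for the new cover. The diagram $D_B$ has two crossings of opposite signs. It has two states of degree $0$, with two circles each, and one state of degree $1$, with a single circle. Let $\eta\colon C^1(D_B)\to\bZ$ be the counit of this circle.

Just before and just after the crossing, $\cB$ refines the new cover. The refinement maps are $\Id\otimes\tau^-$ and $\Id\otimes\tau^+$, where $\tau^\pm\colon C(D_B)\to\bZ$ are the state sums of $B$. Each smoothing of the double arc in $B$ consists of two discs, and the two positions of the dot lie in different discs. Since
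\[\epsilon(ab)=\epsilon(xa)\epsilon(b)+\epsilon(a)\epsilon(xb),\]
we have $\tau^-+\tau^+=\eta\circ d$, after changing the sign of $\eta$ if necessary. The relative sign of the two states is the same on both sides, because there is only one for which the pairing of the two complexes $\Lambda$ is a chain map.

Let $d\zeta=T'(\beta)$ and write $\zeta^\pm=(\Id\otimes\tau^\pm)(\zeta)$. Then $\zeta^-+\zeta^+$ and $(\Id\otimes\eta)T'(\beta)$ differ by a boundary. In the terms of $(\Id\otimes\eta)T'$, the double arc has the unoriented smoothing between $c$ and $B$ and the oriented smoothing beyond $B$, and these are joined by a saddle inside $B$. Sliding this saddle to $c$ shows that $(\Id\otimes\eta)T'=\pm T_\cB h_c$. Therefore the transport across the double arc is
\[\zeta^-\longmapsto\zeta^+=-\zeta^-\pm T_\cB h_c(\beta).\]
The statement follows by composing these $k$ maps.
\end{proof}

\section{States with one merging}

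\begin{df}\label{df:statecycle}
A \emph{state cycle} of a diagram is a state of homological degree $0$, with all circles labelled by $x$, in which every $0$-smoothed crossing joins two different circles.
\end{df}

It is a cycle because $x^2=0$. If $c$ is a positive crossing of $D$, the \emph{band at $c$} is the cobordism from $D$ to its $0$-smoothing at $c$ given by a saddle followed by a first Reidemeister move. It induces the projection onto the states in which $c$ is $0$-smoothed \cite{Pla}. Its projection to $B^3$ has a double arc running from $c$ to a cross-cap, and the preimage of this arc cuts across the half-twisted band of the crossing.

Let $G$ be a connected simple bipartite plane graph. Replacing each vertex with a disc and each edge with a half-twisted band we get a Seifert surface $A_G$, where the twists are chosen so that the boundary diagram $D_G$ is positive. The circles and crossings of the all-$0$ state of $D_G$ are the vertices and edges of $G$. We push the interior of $A_G$ into the $4$-ball.

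Let $\Sigma$ be a surface without dots with boundary diagram $D$, and let $\alpha$ be a state cycle of $D$. The boundary connected sum $F=\Sigma\natural A_G$ has boundary diagram $D\#D_G$. Let $\hat\alpha$ be the state cycle of $D\#D_G$ that extends $\alpha$ by $0$-smoothings. The surface $F$ consists of the bands at all crossings of $D_G$, followed by the deaths of all Seifert circles of $D_G$ but one, followed by $\Sigma$. Hence
\begin{equation}\label{eq:sum}
\Kh(F)(\hat\alpha)=\pm\Kh(\Sigma)(\alpha).
\end{equation}

\begin{df}
Given an edge $e$ of $G$, let $\beta_e\in C^1(D\#D_G)$ be the state obtained from $\hat\alpha$ by changing the smoothing at $e$, with all circles labelled by $x$.
\end{df}

\begin{lemma}\label{lem:edge}
The element $\beta_e$ is a cycle. Moreover, $h_e(\beta_e)=\pm\hat\alpha$, and $h_c(\beta_e)=0$ for every other edge $c$ of $G$.
\end{lemma}

\begin{proof}
The change at $e$ merges two circles. As $G$ is simple, no other crossing joins these two circles, so every $0$-smoothed crossing of $\beta_e$ still joins different circles. The map $h_e$ undoes the merging, and $\Delta(x)=x\otimes x$. The other edges are $0$-smoothed.
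\end{proof}

\begin{remark}
The meaning of these cycles is best seen when $D$ is a crossingless circle. Then $\hat\alpha$ generates the minimal quantum grading. In the next one the generators are the vertices of $G$, in degree $0$, and the elements $\beta_e$, in degree $1$. After signing the vertices according to the bipartition, the differential is the coboundary of $G$. Apply now the change of basis of \cite[Section 5]{CS} to a spanning tree: the vertices are replaced by their total sum and, for each edge $e$ of the tree, by the sum of the vertices on one side of $e$. The total sum is a cycle, and the generator of $e$ cancels against $\beta_e$. The remaining $\beta_e$ form a basis of the homology in degree $1$, dual to the fundamental cycles of $G$. These are the classes used in Section 6.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:a}]
By Lemma \ref{lem:tube}, it is enough to compute the monodromy of a dot that travels in $F$ along a loop freely homotopic to $\gamma$. Put $F$ in the position described above, and cover it with small balls around its triple points and cross-caps. The loop can be drawn in the part of $F$ that lies over the region of $D_G$ and precedes the deaths. The only double curves there are those of the bands at the edges of $G$. We may assume that the loop crosses the double arc of each edge of $\gamma$ once, and no other.

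The length of $\gamma$ is even, because $G$ is bipartite. By Lemmas \ref{lem:dot} and \ref{lem:edge}, the monodromy is the identity if $e$ is not in $\gamma$, and it is $\zeta\mapsto\zeta\pm T_\cB(\hat\alpha)$ otherwise. The latter is the translation by $\pm t_\cB T_\cB(\hat\alpha)$, which equals $\pm\Kh(\Sigma)(\alpha)$ by Lemma \ref{lem:compare} and \eqref{eq:sum}.
\end{proof}

\section{Doubling discs}

In this section we find two topologically isotopic discs that are distinguished by a state cycle even after each of them is replaced with two parallel copies. To this end we isolate a condition on diagrams that survives doubling.

\subsection{Separated pairs}
Given a set $E$ of positive crossings of $D$, write $D_E$ for the diagram obtained by $0$-smoothing them. A surface \emph{begins with $E$} if it is isotopic, relative to the boundary, to the bands at $E$ followed by a surface bounded by $D_E$. If the original surface is a union of discs, then so is the one bounded by $D_E$, since it is obtained by cutting along arcs.

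\begin{df}\label{df:sep}
Let $\Sigma$ and $\Sigma'$ be two unions of disjoint discs with boundary diagram $D$. The pair $(\Sigma,\Sigma')$ is \emph{separated} if there are a set $E$ of positive crossings, a positive crossing $c'\notin E$ and an orientation $o$ of $D_E$, not necessarily the induced one, such that:
\begin{enumerate}
\item $\Sigma$ begins with $E$ and $\Sigma'$ begins with $\{c'\}$;
\item $s(D_E,o)-w(D_E,o)$ is the number of components of $D_E$;
\item each crossing of $E$ joins two different Seifert circles of $(D_E,o)$;
\item $c'$ is negative with respect to $o$.
\end{enumerate}
\end{df}

The crossings of $E\cup\{c'\}$ are self-crossings of components of $D$, so the definition does not depend on the orientation of $D$.

\begin{lemma}\label{lem:sep}
If $(\Sigma,\Sigma')$ is separated, then $D$ has a state cycle $\alpha$ such that $\Kh(\Sigma)(\alpha)=\pm1$ and $\Kh(\Sigma')(\alpha)=0$.
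\end{lemma}

\begin{proof}
Let $\alpha$ be the state $\psi(D_E,o)$, regarded as a state of $D$ in which $E$ is $0$-smoothed. Its $0$-smoothed crossings are those of $E$ and those that are positive for $o$, and all of them join different circles. By (1), (2) and Lemma \ref{lem:psi}, $\Kh(\Sigma)(\alpha)=\pm1$. In particular $\alpha$ has homological degree $0$. By (4), the crossing $c'$ is $1$-smoothed in $\alpha$, so the band at $c'$ sends $\alpha$ to zero.
\end{proof}

\begin{example}\label{ex:946}
Let $D$ be the standard diagram of the pretzel knot $J=P(3,-3,3)$, mirrored if necessary so that the crossings of the first and third columns are positive. The two strands of each column are antiparallel. Let $c'$ and $c$ be the middle crossings of the first and the third column, and set $E=\{c\}$. Smoothing $c$ cuts the third column, so $D_E$ is the closure of the $2$-braid $\sigma^3\sigma^{-3}$ with two positive kinks. This is a $2$-component unlink, and capping it gives a disc $P$ bounded by $J$. In the same way, $c'$ gives a disc $P'$.

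Let $o$ be the braid orientation of $D_E$. Then $s=4$ and $w=2$, and $c$ joins the circles of the two kinks. The strands of the first column are parallel for $o$, so $c'$ becomes negative. Hence $(P,P')$ is separated.
\end{example}

\subsection{Parallel copies}
Given a disc $\Sigma$ bounded by a knot $K$, write $2\Sigma$ for the union of $\Sigma$ and a parallel copy. Its boundary is the union of $K$ and a Seifert longitude.

\begin{lemma}\label{lem:double}
If $(\Sigma,\Sigma')$ is a separated pair of discs bounded by a knot $K$, then $(2\Sigma,2\Sigma')$ is separated for a suitable diagram.
\end{lemma}

\begin{proof}
We first choose the longitude. Let $v$ be a normal vector field along $K$ that represents the Seifert framing and that, near each crossing $c\in E\cup\{c'\}$, is the constant horizontal vector bisecting the oriented tangents of the two strands. If these tangents point north-east and north-west, then $v$ points north. The half-twisted band of $c$ is swept by a horizontal segment that turns from one strand to the other through the east-west direction, so $v$ is transverse to it. We extend $v$ constantly over these bands.

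The band at $c$ cuts the corresponding disc in two, and on each half there is an integer obstruction to extending $v$ as a normal field. The two obstructions add up to zero. Inserting $k$ full twists in $v$ just before the overpass of $c$, and $-k$ just after it, changes them by $\pm k$. This does not affect the framing of $K$, nor the obstructions of the other bands. We may therefore assume that all of them vanish. Then $v$ extends over $\Sigma'$. The bands at $E$ cut $\Sigma$ into discs arranged as a tree, and the sum of their obstructions on each side of each edge is zero. Hence each obstruction is zero, and $v$ extends over $\Sigma$ too.

Let $\tilde D$ be the diagram of $K\cup(K+\delta v)$, for generic $v$ and small $\delta>0$. It is the blackboard $2$-cable of $D$ with some half twists inserted. Near $c\in E\cup\{c'\}$ it is the braid $\sigma_2\sigma_1\sigma_3\sigma_2$, where the letters $\sigma_2$ are $c$ and its translate $c+\delta v$. Let $\tilde E$ consist of the crossings of $E$ and their translates. Then $2\Sigma$ begins with $\tilde E$ and $2\Sigma'$ begins with $\{c'\}$, which is condition (1).

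Smoothing the two letters $\sigma_2$ leaves $\sigma_1\sigma_3$, so $\tilde D_{\tilde E}$ is the blackboard $2$-cable of $D_E$ with half twists inserted. Let $\tilde o$ orient both copies of each component as $o$ does. The Seifert circles of $\tilde o$ are two parallel copies of those of $o$, so $s$ is doubled. The links $D_E$ and $\tilde D_{\tilde E}$ bound disjoint discs, so their linking numbers vanish and their writhes are the sums of the writhes of their components. Thus $w$ is doubled as well, and (2) holds. A crossing of $\tilde E$ joins copies of the two different circles joined by the corresponding crossing of $E$, which gives (3). Finally, the sign of $c'$ is the same for $\tilde o$ and for $o$, which gives (4).
\end{proof}

\subsection{Whitehead doubles}
Orient the two components of $\tilde D$ oppositely and, at a place where they run side by side, join them by a clasp with two positive crossings. The result is a diagram of the untwisted Whitehead double $\mathrm{Wh}(K)$. Smoothing one crossing $c_0$ of the clasp gives back $\tilde D$ with a positive kink. The band at $c_0$ followed by $2\Sigma$ is a disc $\mathrm{Wh}(\Sigma)$ bounded by $\mathrm{Wh}(K)$.

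\begin{lemma}\label{lem:wh}
If $(\Sigma,\Sigma')$ is a separated pair of discs bounded by a knot, then so is $(\mathrm{Wh}(\Sigma),\mathrm{Wh}(\Sigma'))$. The exteriors of these two discs have fundamental group $\bZ$.
\end{lemma}

\begin{proof}
Take $\tilde E\cup\{c_0\}$, $c'$ and $\tilde o$. The kink increases both $s$ and $w$ by one, and $c_0$ joins the circle of the kink to another circle. So Definition \ref{df:sep} is satisfied.

The second assertion is known (see \cite{GHKP}); we recall the argument. The disc $\mathrm{Wh}(\Sigma)$ lies in a tubular neighbourhood $\Sigma\times D^2$ of $\Sigma$. In this $4$-ball it is a ribbon disc for the unknot, so its complement there has group $\bZ$. The meridian of $\Sigma$ is trivial in that group, because the pattern has winding number zero. As this meridian normally generates the group of the exterior of $\Sigma$, van Kampen's theorem gives the result.
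\end{proof}

\begin{proposition}\label{prop:discs}
There is a knot $K$ bounding two discs $Q,Q'\subset B^4$ such that:
\begin{enumerate}
\item A diagram of $\partial(2Q)=\partial(2Q')$ has a state cycle $\alpha$ with $\Kh(2Q)(\alpha)=\pm1$ and $\Kh(2Q')(\alpha)=0$.
\item If $i,i'\colon D^2\times D^2\to B^4$ are tubular neighbourhoods of $Q$ and $Q'$ that agree near $\partial D^2\times D^2$, then there is a homeomorphism $h$ of $B^4$, fixing the boundary, with $h\circ i=i'$.
\end{enumerate}
\end{proposition}

\begin{proof}
With the notation of Example \ref{ex:946}, take $K=\mathrm{Wh}(J)$, $Q=\mathrm{Wh}(P)$ and $Q'=\mathrm{Wh}(P')$. The first part follows from Lemmas \ref{lem:wh}, \ref{lem:double} and \ref{lem:sep}, applied in this order.

For the second part we use the following special case of \cite[Theorem 1.10]{CP}. Let $M$ and $M'$ be compact spin $4$-manifolds with connected boundary and fundamental group $\bZ$, onto which the group of the boundary surjects. Suppose that the Alexander modules of their boundaries and their second homology with coefficients in $\bZ[t^{\pm1}]$ vanish. Then every orientation-preserving homeomorphism $\partial M\to\partial M'$ compatible with the maps to $\bZ$ extends to a homeomorphism $M\to M'$.

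The exteriors of $Q$ and $Q'$ satisfy these hypotheses: their groups are generated by a meridian, $K$ has Alexander polynomial one, and the second homology vanishes for every disc exterior with group $\bZ$ \cite[Section 1.4]{CP}. Define $h$ as the identity on $\partial B^4$ and as $i'\circ i^{-1}$ on the neighbourhood of $Q$, and extend it over the exterior.
\end{proof}

\section{Exotic diffeomorphisms}

\subsection{The model}
Let $K$, $Q$, $Q'$ and $\alpha$ be as in Proposition \ref{prop:discs}. Let $G$ be a connected simple bipartite plane graph with first Betti number $r$, for instance a wedge of $r$ squares. Choose a spanning tree. Write $e_1,\ldots,e_r$ for the remaining edges and $\gamma_1,\ldots,\gamma_r$ for their fundamental cycles, so that $e_k$ belongs to $\gamma_j$ if and only if $j=k$.

Let $A_K\subset S^3$ be the annulus between $K$ and its Seifert longitude, and place $A_G$ in a ball $U\subset S^3$ disjoint from $A_K$. Write $B^4$ as the union of the collar $S^3\times[\frac12,1]$ and an inner ball. Let $S$ be the Seifert surface $A_K\natural A_G$, with its interior pushed in to the level $\frac34$, and let $X$ be its exterior.

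Let $W$ be the collar together with a $0$-framed $2$-handle attached along $K\times\{\frac12\}$. Placing $Q$ or $Q'$ in the inner ball gives two embeddings
\[i,i'\colon W\lra B^4,\]
which are the identity on the collar. The core of the handle, extended radially, is a compressing disc for the core of the annulus in $S$. Let $F\subset W$ be the result of the compression. Then, up to isotopy relative to the boundary,
\begin{equation}\label{eq:F}
i(F)=2Q\natural A_G,\qquad i'(F)=2Q'\natural A_G.
\end{equation}
Conversely, $S$ is isotopic in $W$ to the result of attaching to $F$ a thin tube along the arc $\lambda$ dual to the compressing disc. Let $p$ be the endpoint of $\lambda$ in the component of $F$ that contains $A_G$.

\begin{lemma}\label{lem:model}
For each $j$ there is a slide in $W$ that moves $p$ around a loop freely homotopic to $\gamma_j$.
\end{lemma}

\begin{proof}
Draw $\gamma_j$ in $A_G$. Its radial push-off towards the inner ball lies in $U\times(\frac12,\frac34)$, which is contractible and disjoint from $F$. Join $\gamma_j$ to $p$ by a path in $F$, with a normal vector field that is tangent to $\lambda$ at $p$. We get a loop in $F$ based at $p$, together with a push-off that is null-homotopic in $W\smallsetminus F$.

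By isotopy extension, there is an isotopy $g_t$ of $W$ that preserves $F$ and carries $p$, with the tangent vector of $\lambda$, along this loop and its normal field. We may take it supported away from a subarc of $\lambda$ ending at $q$, and with $g_1$ equal to the identity near $p$. The arcs $g_1(\lambda)$ and $\lambda$ agree near $p$ and along that subarc. They are homotopic in the complement of $F$ relative to these pieces, as they differ by the push-off. In dimension four homotopic arcs are isotopic, so we can continue $g_t$ by an isotopy supported away from $F$ and the subarc, after which $\lambda$ is fixed pointwise.

The final map acts on the normal bundle of $\lambda$ by an element of $\pi_1(SO(3))$. If this element is not trivial, continue with a full rotation of a neighbourhood of $p$ about $\lambda$, which turns the tangent plane of $F$ and preserves both $F$ and $\lambda$. By uniqueness of tubular neighbourhoods, a last isotopy makes the final map the identity near $\lambda$.
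\end{proof}

Conjugating by an isotopy that carries the tubed surface to $S$, we obtain isotopies $G^j_t$ of $W$, supported in the interior, with $G^j_1(S)=S$. Extending by the identity, they give isotopies of $B^4$
\[a^j_t=i\circ G^j_t\circ i^{-1},\qquad b^j_t=i'\circ G^j_t\circ (i')^{-1}.\]
The maps $a^j_1$ and $b^j_1$ preserve $S$ and agree near it, because $S$ lies in the collar. Therefore
\[f_j=a^j_1\circ(b^j_1)^{-1}\]
is the identity near $S\cup\partial B^4$. Taking the neighbourhood of $S$ small enough, $f_j$ restricts to a diffeomorphism of $X$ that fixes $\partial X$.

\subsection{From diffeomorphisms to loops}
\begin{lemma}\label{lem:shrink}
Let $\Phi_t$ be a smooth isotopy of $B^4$, supported in the interior, with $\Phi_0=\Id$ and with $\Phi_1$ equal to the identity outside $X$. If $\Phi_1|_X$ is smoothly isotopic to the identity relative to $\partial X$, then the loop of surfaces $\Phi_t(S)$ is null-homotopic.
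\end{lemma}

\begin{proof}
We may assume that the isotopy of $X$ is supported in its interior. Concatenating it with $\Phi_t$ gives a loop $\Psi_t$ of diffeomorphisms of $B^4$ based at the identity, and $\Psi_t(S)$ is homotopic to $\Phi_t(S)$. Choose a path $\iota_s$ of embeddings of $B^4$ into itself, from the identity to an embedding whose image misses $S$. The loops $\iota_s\Psi_t\iota_s^{-1}$, extended by the identity and applied to $S$, give a homotopy from $\Psi_t(S)$ to the constant loop.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:b}]
By Proposition \ref{prop:discs}(2), there is a homeomorphism $h$ of $B^4$, equal to the identity on the collar, with $h\circ i=i'$. Hence $b^j_1=h\,a^j_1\,h^{-1}$. The Alexander trick in the inner ball gives a topological isotopy $h_s$ from the identity to $h$ that fixes the collar. The homeomorphisms
\[a^j_1\circ h_s\circ(a^j_1)^{-1}\circ h_s^{-1}\]
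go from the identity to $f_j$, and all of them are the identity on a fixed neighbourhood of $S\cup\partial B^4$. This proves (i).

Consider now the loops of surfaces $\ell_j=a^j_t(S)$ and $\ell'_j=b^j_t(S)$. By \eqref{eq:F}, up to free homotopy they are obtained by sliding the foot of a tube around $\gamma_j$, on $2Q\natural A_G$ and on $2Q'\natural A_G$ respectively. Let $\beta_{e_1},\ldots,\beta_{e_r}$ be the cycles associated to $\alpha$. By Theorem \ref{thm:a} and Proposition \ref{prop:discs}(1),
\[\kappa_{\beta_{e_k}}(\ell_j)=\begin{cases}\text{translation by }\pm1&\text{if }j=k,\\ \Id&\text{if }j\neq k,\end{cases}\qquad\qquad \kappa_{\beta_{e_k}}(\ell'_j)=\Id.\]

Suppose that a word in $f_1,\ldots,f_r$ is trivial in $\pi_0\Diff(X,\partial X)$. Let $\Phi_t$ be the same word in the isotopies $a^j_t\circ(b^j_t)^{-1}$. Evaluation at $S$ takes products of isotopies whose final maps preserve $S$ to products of loops, up to homotopy. So $\kappa_{\beta_{e_k}}$ sends the loop $\Phi_t(S)$ to the translation by $\pm n_k$, where $n_k$ is the exponent sum of $f_k$ in the word. By Lemma \ref{lem:shrink} this loop is null-homotopic, and thus $n_k=0$ for every $k$. Hence the exponent sums define a surjection onto $\bZ^r$ from the subgroup generated by the $r$ classes $[f_j]$. This proves (ii).
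\end{proof}

\end{document}
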